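\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ntn}[thm]{Notations}
\newtheorem{rem}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\K}{\mathbb{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\rk}{\mathbf{R}}
\newcommand{\Det}{\operatorname{det}}
\newcommand{\per}{\operatorname{perm}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\cha}{\operatorname{char}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Span}{\operatorname{span}}

\begin{document}

\title[Ranks of Determinant and Permanent Tensors]{Ranks of Determinant and Permanent Tensors beyond Recursive Koszul Flattenings}
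\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $\rk(\Det_n)\ge (n+4)(n-1)n^{n-4}/(n-2)!$ for $n\ge4$ in characteristic zero or greater than $\lceil n/2\rceil$. This improves the bound $n^{n-1}/(n-1)!$ of Han--Ju--Kim for every such $n$. We also show that $\rk(\per_n)=2^{n-1}$ over every field of characteristic $\neq2$, which answers a question of the same authors, and we separate $\Det_n$ from $\per_n$ over all these fields for $n\ge3$. Finally, we prove that $\rk(\Det_n)\le n^{0.84n}$ for large $n$.
\end{abstract}

\keywords{tensor rank, Koszul flattening, determinant, permanent}
\subjclass[2020]{Primary 14N07, Secondary 15A15, 15A69}

\maketitle

\section{Introduction}

A decomposition of a tensor $T$ into decomposable tensors is a formula for $T$ as a sum of products of linear forms, and the tensor rank $\rk(T)$ is the length of the shortest such formula. Two basic test cases are the determinant and permanent tensors. For a field $\K$ and $V=\K^n$ with basis $e_1,\dots,e_n$, they are the elements
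\[
\Det_n=\sum_{\sigma\in\mathfrak{S}_n}\sgn(\sigma)\,e_{\sigma(1)}\otimes\cdots\otimes e_{\sigma(n)},
\qquad
\per_n=\sum_{\sigma\in\mathfrak{S}_n}e_{\sigma(1)}\otimes\cdots\otimes e_{\sigma(n)}
\]
of $V^{\otimes n}$. Glynn's formula \cite{Gly} gives $\rk(\per_n)\le2^{n-1}$ if $\cha(\K)\ne2$. Houston, Goucher and Johnston \cite{HGJ} bounded $\rk(\Det_n)$ by the Bell number $\mathcal{B}_n=n^{(1-o(1))n}$, and Ju, Choi and Kim \cite{JCK} lowered this to $\mathcal{B}_n-2^{n-1}+n+1$ when $\cha(\K)\neq2$. Over $\mathbb{F}_2$, where the two tensors coincide, Ragel \cite{Rag} proved that the rank is $2^n-n$.

In characteristic zero, the best lower bounds known to us are those of Han, Ju and Kim \cite{HJK}, which followed the work of Derksen \cite{Der} and Krishna--Makam \cite{KM}. They use the recursive form \cite{HOOS} of the Koszul flattening \cite{LO} to prove that the border rank of $\Det_n$, and hence its rank, is at least $n^{n-1}/(n-1)!$. They also determine $\rk(\Det_4)=12$ and $\rk(\per_4)=8$ in characteristic $\neq2$ by computer, and they ask whether $\rk(\per_n)=2^{n-1}$ for all $n$.

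A flattening bound compares the rank of one matrix with the ranks of its summands. Our arguments use in addition the linear spaces spanned by parts of the summands. The following tables compare the results in characteristic zero.

\begin{table}[h!]
\centering
\begin{tabular}{|c|c|c|c|c|c|}
\hline
$n$ & 4 & 5 & 6 & 7 & 8\\
\hline
Krishna--Makam \cite{KM} & - & 17 & - & 62 & -\\
Han--Ju--Kim \cite{HJK} & 12 & 27 & 65 & 164 & 417\\
Theorem \ref{thm:DetLower} & 12 & 30 & 75 & 189 & 478\\
\hline
Upper bound \cite{JCK} & 12 & 42 & 178 & 821 & 4021\\
\hline
\end{tabular}
\vspace{5pt}
\caption{Bounds for $\rk(\Det_n)$}
\end{table}

\begin{table}[h!]
\centering
\begin{tabular}{|c|c|c|c|c|c|}
\hline
$n$ & 4 & 5 & 6 & 7 & 8\\
\hline
Krishna--Makam \cite{KM} & - & 13 & - & 42 & -\\
Han--Ju--Kim \cite{HJK} & 8 & 15 & 29 & 55 & -\\
Theorem \ref{thm:Perm} (exact) & 8 & 16 & 32 & 64 & 128\\
\hline
\end{tabular}
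\vspace{5pt}
\caption{Lower bounds for $\rk(\per_n)$}
\end{table}

More precisely, if $n\ge4$ and $\cha(\K)$ is zero or exceeds $\lceil n/2\rceil$, we prove (Theorem \ref{thm:DetLower}) that
\[
\rk(\Det_n)\ \ge\ \Bigl(1+\frac2n-\frac7{n^2}+\frac4{n^3}\Bigr)\frac{n^{n-1}}{(n-1)!}.
\]
Over every field of characteristic $\ne2$ and for all $n\ge3$, we obtain
\[
\rk(\per_n)=2^{n-1}<2^{n-1}+n-2\le\rk(\Det_n)
\]
(Theorems \ref{thm:Perm} and \ref{thm:Separation}). Thus Glynn's formula is optimal, and the separation of \cite{HJK} holds in every characteristic in which the two tensors differ. We also settle the case of $\rk(\Det_4)$ left open in \cite{HJK} (Theorem \ref{thm:Det4}). In the other direction, we show that $\rk(\Det_n)\le n^{0.84n}$ for large $n$ (Theorem \ref{thm:DetUpper}). To our knowledge, this is the first bound of the form $n^{cn}$ with $c<1$ in characteristic zero.

Our lower bounds concern the rank and not the border rank. The gain over $n^{n-1}/(n-1)!$ has order $e^n/n^{3/2}$, so the exponential rate $e$ is unchanged. We have not been able to decide whether $\rk(\Det_n)$ is superexponential.

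The paper is organized as follows. Section \ref{sec:prelim} fixes notation and collects two facts from linear algebra. Section \ref{sec:flat} strengthens flattening bounds for tensors with two skew-symmetric pairs of factors. Section \ref{sec:det} contains the lower and upper bounds for the determinant. Section \ref{sec:perm} computes the rank of the permanent and proves the separation.

\section{Preliminaries}\label{sec:prelim}

\begin{ntn}
We use the following conventions:
\begin{itemize}
\item all vector spaces are finite dimensional over $\K$, and $V=\K^n$;
\item $S^2V$ and $\Lambda^kV$ are quotients of tensor powers of $V$, with products $ab$ and $a\wedge b$;
\item $\iota_k:\Lambda^kV\to V^{\otimes k}$ is the injection
\[
v_1\wedge\cdots\wedge v_k\mapsto\sum_{\sigma\in\mathfrak{S}_k}\sgn(\sigma)\,v_{\sigma(1)}\otimes\cdots\otimes v_{\sigma(k)},
\]
so that $\Det_n=\iota_n(e_1\wedge\cdots\wedge e_n)$.
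\end{itemize}
\end{ntn}

\subsection{Tensor Rank}

\begin{dfn}[Tensor rank]
Tensors of the form $v_1\otimes\cdots\otimes v_d$ are called \emph{decomposable}. The \emph{rank} $\rk(T)$ is the least number of decomposable tensors with sum $T$.
\end{dfn}

The rank does not increase when we extend the field or apply linear maps to the factors. Contracting the last factor of $\Det_{n+1}$ with $e_{n+1}^*$ shows that $\rk(\Det_n)\le\rk(\Det_{n+1})$. We regard tensors of order two as matrices.

\begin{lem}[Sylvester's inequality]\label{lem:Sylvester}
Let $M=\sum_{t=1}^Ny_t\otimes z_t$, and put $Y=\Span\{y_t\}$ and $Z=\Span\{z_t\}$. Then $Y$ contains the column space of $M$, $Z$ contains its row space, and
\[
N\ge\dim Y+\dim Z-\rank(M).
\]
\end{lem}

\begin{proof}
We have $M=PQ$, where $P$ has columns $y_t$ and $Q$ has rows $z_t$. Hence $\rank(M)\ge\rank(Q)-\dim\ker P=\dim Z-(N-\dim Y)$.
\end{proof}

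\subsection{Koszul Maps}

For $0\le k\le n-1$, define $\rho_k:\Lambda^{k+1}V\otimes\Lambda^kV\to\Lambda^kV\otimes\Lambda^{k+1}V$ by
\[
\rho_k\bigl((v_0\wedge\cdots\wedge v_k)\otimes\eta\bigr)=\sum_{i=0}^k(-1)^{k-i}(v_0\wedge\cdots\widehat{v_i}\cdots\wedge v_k)\otimes(v_i\wedge\eta).
\]
Over $\mathbb{C}$, the next lemma is \cite[Lemma 4.1]{HJK}. The standard $\mathfrak{sl}_2$ argument also covers positive characteristic.

\begin{lem}\label{lem:rho}
If $\cha(\K)=0$ or $\cha(\K)>\lceil n/2\rceil$, then $\rho_k$ is an isomorphism.
\end{lem}

\begin{proof}
First let $\K=\mathbb{Q}$, and identify $\Lambda^\bullet(V\oplus V)$ with $\Lambda^\bullet V\otimes\Lambda^\bullet V$. Let $E$ and $F$ be the derivations induced by $(v,w)\mapsto(w,0)$ and $(v,w)\mapsto(0,v)$. They generate an action of $\mathfrak{sl}_2$ in which $\Lambda^iV\otimes\Lambda^jV$ has weight $i-j$. The weight one subspace of $\Lambda^{2k+1}(V\oplus V)$ is $\Lambda^{k+1}V\otimes\Lambda^kV$, and $F$ restricts to $\rho_k$ on it.

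The largest weight of $\Lambda^{2k+1}(V\oplus V)$ is $2d-1$, where $d=\min\{k+1,n-k\}\le\lceil n/2\rceil$. In the irreducible representation of highest weight $2i-1$, the operator $EF$ acts on the weight one line by $i^2$. Therefore $\prod_{i=1}^d(EF-i^2)=0$ on $\Lambda^{k+1}V\otimes\Lambda^kV$. This is an identity of integer matrices, so it holds over every field. If $d!\neq0$ in $\K$, then $EF$ is invertible and $\rho_k$ is injective. Its source and target have the same dimension.
\end{proof}

\section{Flattenings of Tensors with Skew-Symmetric Pairs}\label{sec:flat}

Let $d\ge4$, and let $\phi:V^{\otimes(d-4)}\to B\otimes A^*$ be a linear map. For $T\in V^{\otimes d}$, we apply $\phi$ to all factors except the first two and the last two, and obtain a matrix
\[
T_\phi\in(V\otimes V\otimes B)\otimes(A^*\otimes V\otimes V).
\]
If $\phi$ sends decomposable tensors to matrices of rank at most $\ell$, then the usual flattening bound is $\ell\cdot\rk(T)\ge\rank(T_\phi)$. In this section we gain a factor $1+4/n$ when $T$ is skew-symmetric in both outer pairs. The source of the gain is the following inequality.

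\begin{lem}\label{lem:key}
For any finite family of vectors $a_t,b_t\in V$ and $m_t\in B$, we have
\[
n\cdot\dim\Span\{a_tb_t\otimes m_t\}\ \ge\ 2\cdot\dim\Span\{(a_t\wedge b_t)\otimes m_t\}.
\]
\end{lem}

\begin{proof}
The expression $a\otimes(v\wedge b)+b\otimes(v\wedge a)$ is trilinear and symmetric in $a,b$. So there is a linear map
\[
\Psi:V\otimes S^2V\to V\otimes\Lambda^2V,\qquad v\otimes ab\mapsto a\otimes(v\wedge b)+b\otimes(v\wedge a).
\]
It satisfies $\Psi(a\otimes ab)=a\otimes(a\wedge b)$ and $\Psi(b\otimes ab)=-b\otimes(a\wedge b)$.

Put $Q=\Span\{a_tb_t\otimes m_t\}$ and $w_t=(a_t\wedge b_t)\otimes m_t$. Choose a set $I$ of indices such that $\{w_t\}_{t\in I}$ is a basis of $\Span\{w_t\}$. For $t\in I$, the vectors $a_t$ and $b_t$ are linearly independent because $w_t\ne0$. Since the $w_t$ with $t\in I$ are also linearly independent, so are the $2|I|$ tensors
\[
a_t\otimes w_t,\qquad b_t\otimes w_t\qquad(t\in I).
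\]
All of them lie in $(\Psi\otimes\id_B)(V\otimes Q)$, whose dimension is at most $n\dim Q$.
\end{proof}

\begin{lem}\label{lem:excess}
Assume $\cha(\K)\ne2$. Let $Y\subset V\otimes V\otimes B$ be spanned by decomposable tensors, and let $C\subset Y$ be a subspace whose elements are skew-symmetric in the first two factors. Then $\dim Y\ge(1+\frac2n)\dim C$.
\end{lem}

\begin{proof}
Let $\pi_+$ and $\pi_-$ be the quotient maps from $V\otimes V\otimes B$ to $S^2V\otimes B$ and to $\Lambda^2V\otimes B$. As $\cha(\K)\neq2$, the map $\pi_+$ vanishes on $C$ and $\pi_-$ is injective on $C$. By Lemma \ref{lem:key},
\[
\dim Y-\dim C\ \ge\ \dim\pi_+(Y)\ \ge\ \frac2n\dim\pi_-(Y)\ \ge\ \frac2n\dim C.\qedhere
\]
\end{proof}

\begin{thm}\label{thm:Flat}
Assume $\cha(\K)\ne2$. Let $T\in V^{\otimes d}$ be skew-symmetric in its first two factors and in its last two factors. If $\phi$ sends decomposable tensors to matrices of rank at most $\ell$, then
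\[
\ell\cdot\rk(T)\ \ge\ \Bigl(1+\frac4n\Bigr)\rank(T_\phi).
\]
\end{thm}

\begin{proof}
Take a decomposition of $T$ with $\rk(T)$ terms. Write the image under $\phi$ of the middle part of each term as a sum of at most $\ell$ matrices of rank one. This gives
\[
T_\phi=\sum_{t=1}^Ny_t\otimes z_t,\qquad N\le\ell\cdot\rk(T),
\]
where all $y_t\in V\otimes V\otimes B$ and $z_t\in A^*\otimes V\otimes V$ are decomposable. Let $Y$ and $Z$ be their spans. The column space of $T_\phi$ lies in $Y$, and the row space lies in $Z$. Both consist of tensors that are skew-symmetric in the two factors $V$. By Lemma \ref{lem:excess}, $\dim Y$ and $\dim Z$ are at least $(1+\frac2n)\rank(T_\phi)$. Lemma \ref{lem:Sylvester} now gives $N\ge(1+\frac4n)\rank(T_\phi)$.
\end{proof}

\begin{rem}
Lemma \ref{lem:key} is sharp. For the pairs $(e_i+e_j,\,e_i-e_j)$ with $i<j$ in characteristic $\ne2$, the products span a space of dimension $n-1$ and the wedges span $\Lambda^2V$. The proof of Theorem \ref{thm:Flat} does not apply to the border rank, since tensors approximating $T$ need not be skew-symmetric.
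\end{rem}

\section{Determinant Tensors}\label{sec:det}

\subsection{Lower Bounds}

We use the Koszul maps of \cite{HJK} on the $n-4$ middle factors of $\Det_n$, and leave the two outer pairs to Theorem \ref{thm:Flat}.

\begin{thm}\label{thm:DetLower}
Let $n\ge4$. If $\cha(\K)=0$ or $\cha(\K)>\lceil n/2\rceil$, then
\[
\rk(\Det_n)\ \ge\ \frac{(n+4)(n-1)\,n^{n-4}}{(n-2)!}\ =\ \frac{(n+4)(n-1)^2}{n^3}\cdot\frac{n^{n-1}}{(n-1)!}.
\]
\end{thm}

\begin{proof}
Put $A=\bigotimes_{k=2}^{n-3}\Lambda^kV$ and $B=\bigotimes_{k=2}^{n-3}\Lambda^{k+1}V$, with $A=B=\K$ if $n=4$. Define $\phi:V^{\otimes(n-4)}\to\operatorname{Hom}(A,B)$ by
\[
\phi(v_3\otimes\cdots\otimes v_{n-2})(\eta_2\otimes\cdots\otimes\eta_{n-3})=(v_3\wedge\eta_2)\otimes\cdots\otimes(v_{n-2}\wedge\eta_{n-3}).
\]
Wedging with a nonzero vector has rank $\binom{n-1}{k}$ on $\Lambda^kV$. So we may take $\ell=\prod_{k=2}^{n-3}\binom{n-1}{k}$.

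We view $(\Det_n)_\phi$ as a map $V^*\otimes V^*\otimes A\to V\otimes V\otimes B$. Contraction with the last two factors of $\Det_n$ maps $V^*\otimes V^*$ onto $\iota_{n-2}(\Lambda^{n-2}V)$. Hence $(\Det_n)_\phi$ has the same image as the map
\[
\Theta:\Lambda^{n-2}V\otimes A\to V\otimes V\otimes B
\]
that sends $\omega\otimes\eta$ to the result of applying the last $n-4$ factors of $\iota_{n-2}(\omega)$ to $\eta$ through $\phi$. The identity
\[
\iota_{k+1}(v_0\wedge\cdots\wedge v_k)=\sum_{i=0}^k(-1)^{k-i}\,\iota_k(v_0\wedge\cdots\widehat{v_i}\cdots\wedge v_k)\otimes v_i
\]
shows that wedging the last factor of $\iota_{k+1}(\omega')$ with $\eta_k$ gives $(\iota_k\otimes\id)\rho_k(\omega'\otimes\eta_k)$. Thus $\Theta$ is the composition of $\rho_{n-3},\rho_{n-4},\dots,\rho_2$ and finally $\iota_2$, each tensored with identity maps. By Lemma \ref{lem:rho}, $\Theta$ is injective. Therefore
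\[
\frac{\rank((\Det_n)_\phi)}{\ell}=\binom n2\prod_{k=2}^{n-3}\frac{\binom nk}{\binom{n-1}{k}}=\binom n2\prod_{k=2}^{n-3}\frac{n}{n-k}=\frac{(n-1)\,n^{n-3}}{(n-2)!}.
\]
The hypothesis implies $\cha(\K)\neq2$, so Theorem \ref{thm:Flat} multiplies this bound by $(n+4)/n$.
\end{proof}

Since $(n+4)(n-1)^2-n^3=2n^2-7n+4>0$ for $n\ge4$, this bound always exceeds $n^{n-1}/(n-1)!$. For $n=4$ it gives the exact value without a computer. That value was known in characteristic $\neq2$ \cite[Theorem 4.7]{HJK} and over $\mathbb{F}_2$ \cite{HGJ}, and the border rank over $\mathbb{C}$ is also $12$ \cite{HJK2}. A variant of our argument covers the remaining fields.

\begin{thm}\label{thm:Det4}
Over every field, $\rk(\Det_4)=12$.
\end{thm}

\begin{proof}
The upper bound is contained in \cite[Theorem 4.7]{HJK} if $\cha(\K)\ne2$, and in the bound $2^n-n$ of \cite[Corollary 13]{HGJ} if $\cha(\K)=2$.

Let $\Det_4=\sum_{t=1}^ra_t\otimes b_t\otimes c_t\otimes d_t$ with nonzero terms, and regard it as a matrix in $V^{\otimes2}\otimes V^{\otimes2}$. Its column space is $C=\iota_2(\Lambda^2V)$, which has dimension $6$ and is the kernel of $V\otimes V\to S^2V$. Put $Y=\Span\{a_t\otimes b_t\}$ and $Q=\Span\{a_tb_t\}$. Since $C\subset Y$, we have $\dim Y=6+\dim Q$.

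Suppose $\dim Q\le2$. After reordering, $Q$ is spanned by $a_1b_1$ and $a_2b_2$. Then every $a_t$ and $b_t$ lies in $W=\Span\{a_1,b_1,a_2,b_2\}$. As $C\subset W\otimes W$, these four vectors form a basis of $V$. The quadric $\lambda a_1b_1+\mu a_2b_2$ is then irreducible when $\lambda\mu\neq0$. So each $a_t\otimes b_t$ is proportional to $a_i\otimes b_i$ or $b_i\otimes a_i$ for some $i\in\{1,2\}$. This gives $\dim Y\le4$, a contradiction.

Hence $\dim Y\ge9$, and likewise $\dim\Span\{c_t\otimes d_t\}\ge9$. Lemma \ref{lem:Sylvester} gives $r\ge9+9-6=12$.
\end{proof}

\subsection{Upper Bounds}

Derksen \cite{Der} combined a short formula for $\Det_3$ with Laplace expansion, and saved an exponential factor over $n!$. We use a short formula for a fixed $\Det_m$ at each of the $\Theta(\log n)$ levels of a recursion. The splitting into blocks below is similar in spirit to the Kronecker scaling of set partitioning tensors in \cite{BKKN}.

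\begin{pro}\label{pro:Recursion}
Let $a,b,m,g$ be positive integers with $ab=mg$, and assume $m!\ne0$ in $\K$. Then
\[
\rk(\Det_{ab})\le\left(\binom{a+m-1}{m}\rk(\Det_m)\right)^{g}\rk(\Det_b)^a.
\]
\end{pro}

\begin{proof}
Let $n=ab$. For a set $J\subset\{1,\dots,n\}$, let $e_J$ be the wedge of the $e_j$, $j\in J$, in increasing order. For nonnegative integers $c=(c_1,\dots,c_a)$ with sum $|J|$, put
\[
\Delta_c(J)=\sum\sgn(I_1,\dots,I_a)\,e_{I_1}\otimes\cdots\otimes e_{I_a}\ \in\ \Lambda^{c_1}V\otimes\cdots\otimes\Lambda^{c_a}V.
\]
The sum runs over the ordered partitions of $J$ with $|I_i|=c_i$, and the sign is defined by $e_{I_1}\wedge\cdots\wedge e_{I_a}=\sgn(I_1,\dots,I_a)\,e_J$. Laplace expansion says that $\Det_n=\iota_b^{\otimes a}(D)$, where $D=\Delta_{(b,\dots,b)}(\{1,\dots,n\})$. We call $\eta_1\otimes\cdots\otimes\eta_a$ \emph{pure} if each $\eta_i$ is a scalar multiple of a wedge of vectors.

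Divide $\{1,\dots,n\}$ into consecutive intervals $J_1,\dots,J_g$ of length $m$, and group the terms of $D$ according to the matrix $c_{ij}=|I_i\cap J_j|$. The inversions between different intervals contribute the sign
\[
\varepsilon(c)=(-1)^{\sum_{i'<i,\ j<j'}c_{ij}c_{i'j'}},
\]
which depends only on this matrix. Hence
\begin{equation}\label{eq:blocks}
D=\sum_{c}\varepsilon(c)\,\Delta_{c^1}(J_1)\bullet\cdots\bullet\Delta_{c^g}(J_g).
\end{equation}
Here $c$ runs over the $a\times g$ matrices of nonnegative integers with row sums $b$ and column sums $m$, $c^j$ is the $j$th column of $c$, and $\bullet$ is the slotwise wedge product, taken without additional signs. There are at most $\binom{a+m-1}{m}^g$ such matrices.

The tensor $\iota_m(e_{J_j})$ is a copy of $\Det_m$. Wedging its factors in consecutive groups of sizes $c_{1j},\dots,c_{aj}$ gives $c_{1j}!\cdots c_{aj}!\,\Delta_{c^j}(J_j)$, and this coefficient is nonzero in $\K$. So $\Delta_{c^j}(J_j)$ is a sum of at most $\rk(\Det_m)$ pure tensors. A slotwise wedge of pure tensors is pure. By \eqref{eq:blocks}, $D$ is therefore a sum of at most $\bigl(\binom{a+m-1}{m}\rk(\Det_m)\bigr)^g$ pure tensors.

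Finally, $\iota_b(w_1\wedge\cdots\wedge w_b)$ is the image of $\Det_b$ under the map $e_s\mapsto w_s$ on each factor. Thus $\iota_b^{\otimes a}$ sends every pure tensor to a tensor of rank at most $\rk(\Det_b)^a$.
\end{proof}

\begin{thm}\label{thm:DetUpper}
Over every field, $\rk(\Det_n)\le n^{0.84n}$ for all sufficiently large $n$.
\end{thm}

\begin{proof}
By \cite[Theorem 1]{HGJ}, $\Det_n$ is a sum of decomposable tensors indexed by the $\mathcal{B}_n$ partial partitions $P$ of $\{1,\dots,n\}$ without singletons, and the term of $P$ has coefficient $\pm|P|!$, where $|P|$ is the number of parts. In characteristic $p>0$, only terms with $|P|<p$ survive, so $\rk(\Det_n)\le p^n$. We may therefore assume that $\cha(\K)$ is zero or greater than $1000$.

Take $m=1000$ and $a=2000$. The series $\sum_k\mathcal{B}_kx^k/k!=\exp(e^x-1)$ has positive coefficients. Evaluating it at $x=5.25$, where $e^x<191$, gives
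\[
\rk(\Det_m)\le\mathcal{B}_m\le m!\,\frac{e^{190}}{5.25^m}<m!\Bigl(\frac{1.21}{5.25}\Bigr)^m.
\]
By the inequality of arithmetic and geometric means,
\[
m!\binom{a+m-1}{m}=a(a+1)\cdots(a+m-1)\le2500^m.
\]
Since $2500\cdot1.21/5.25<577$, Proposition \ref{pro:Recursion} with $g=2b$ yields
\[
\rk(\Det_{ab})\le577^{ab}\,\rk(\Det_b)^a\qquad\text{for all }b\ge1.
\]

Put $f(n)=\ln\rk(\Det_n)$, $n_j=\lceil n/a^j\rceil$ and $d=\lceil\log_an\rceil$. The function $f$ is nondecreasing and $n_j\le an_{j+1}$, so $f(n_j)\le an_{j+1}\ln577+af(n_{j+1})$. Also $f(n_d)=f(1)=0$. Using $a^jn_j\le n+a^j$ and $a^d<an$, we obtain
\[
f(n)\le\ln577\sum_{j=1}^da^jn_j\le(dn+2an)\ln577=\frac{\ln577}{\ln2000}\,n\ln n+O(n).
\]
The theorem follows because $\ln577/\ln2000<0.837$.
\end{proof}

\section{Permanent Tensors}\label{sec:perm}

The Waring rank of $x_1\cdots x_n$ over $\mathbb{C}$ was computed in \cite{RS,CCG} by adding up a Hilbert function over all degrees, and partially symmetric versions were studied in \cite{GOV}. We adapt the idea of summing over degrees to decompositions without any symmetry. The argument applies to both of our tensors.

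Let $T$ be $\per_n$ or $\Det_n$, viewed as a multilinear form on $V^*$, and let $z_1,\dots,z_n$ be the dual basis of $V^*$. Let $\cA=\bigoplus_s\cA_s$ be the algebra $\K[z_1,\dots,z_n]/(z_1^2,\dots,z_n^2)$ in the first case, and the exterior algebra of $V^*$ in the second. The squarefree monomials form a basis of $\cA$, and the following hold in both cases:
\begin{itemize}
\item[(a)] $\alpha_1\cdots\alpha_n=T(\alpha_1,\dots,\alpha_n)\,z_1\cdots z_n$ for $\alpha_i\in\cA_1=V^*$;
\item[(b)] the multiplication $\cA_s\times\cA_{n-s}\to\cA_n$ is a perfect pairing;
\item[(c)] $\{\omega\in\cA\mid\omega z_1=0\}$ equals the two-sided ideal $\cA z_1$.
\end{itemize}

Fix a decomposition $T=\sum_{t=1}^rv_{t,1}\otimes\cdots\otimes v_{t,n}$ with nonzero terms. We give $\K^r$ the coordinatewise product and define
\[
x_i:V^*\to\K^r,\qquad x_i(\alpha)=\bigl(\alpha(v_{1,i}),\dots,\alpha(v_{r,i})\bigr).
\]
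Let $M_s\subset\K^r$ be the span of the products $x_1(\alpha_1)\cdots x_s(\alpha_s)$, where $M_0$ is spanned by $(1,\dots,1)$.

\begin{lem}\label{lem:chain}
Assume that $\K$ is infinite. For $0\le s\le n-2$, we have
\[
\dim M_{s+1}\ge\dim M_s+\binom{n-1}{s+1}.
\]
\end{lem}

\begin{proof}
For each $j$ there is a surjective linear map
\[
\varphi_j:M_j\to\cA_j,\qquad x_1(\alpha_1)\cdots x_j(\alpha_j)\mapsto\alpha_1\cdots\alpha_j.
\]
To see that it is well defined, take a linear relation among the products on the left. Multiply it by $x_{j+1}(\alpha_{j+1})\cdots x_n(\alpha_n)$ and add the $r$ coordinates. By (a), the corresponding combination in $\cA_j$ is annihilated by $\cA_{n-j}$, so it is zero by (b). Note that
\begin{equation}\label{eq:mult}
\varphi_{s+1}\bigl(f\,x_{s+1}(\alpha)\bigr)=\varphi_s(f)\,\alpha\qquad(f\in M_s,\ \alpha\in V^*).
\end{equation}

Since $\K$ is infinite, we can choose $\beta\in V^*$ such that all coordinates of $u=x_{s+1}(\beta)$ are nonzero. Put $w=x_{s+1}(z_1)$ and
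\[
M'=\{f\in M_s\mid fw=0\},\qquad N=M_sw+M'u\ \subset\ M_{s+1}.
\]
The elements of $M_sw$ are supported on the coordinates where $w\neq0$, while those of $M'u$ are supported on the coordinates where $w=0$. Hence the sum is direct, and
\[
\dim N=(\dim M_s-\dim M')+\dim M'=\dim M_s.
\]

By \eqref{eq:mult}, $\varphi_{s+1}(M_sw)\subset\cA z_1$. If $f\in M'$, then \eqref{eq:mult} gives $\varphi_s(f)z_1=0$. By (c), $\varphi_s(f)$ lies in $\cA z_1$, and so does $\varphi_{s+1}(fu)=\varphi_s(f)\beta$. Thus $\varphi_{s+1}$ induces a surjection from $M_{s+1}/N$ onto $\cA_{s+1}/\cA_sz_1$, which has dimension $\binom{n-1}{s+1}$.
\end{proof}

The next theorem answers \cite[Question 5.8]{HJK}.

\begin{thm}\label{thm:Perm}
If $\cha(\K)\ne2$, then $\rk(\per_n)=2^{n-1}$ for every $n\ge1$.
\end{thm}

\begin{proof}
The upper bound is Glynn's formula \cite{Gly}. For the lower bound, we may extend $\K$ to an infinite field. Then Lemma \ref{lem:chain} shows that any decomposition with $r$ terms satisfies
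\[
r\ge\dim M_{n-1}\ge\sum_{j=0}^{n-1}\binom{n-1}{j}=2^{n-1}.\qedhere
\]
\end{proof}

For the determinant, Lemma \ref{lem:excess} improves the second step of this sum.

\begin{thm}\label{thm:Separation}
If $\cha(\K)\neq2$ and $n\ge3$, then
\[
\rk(\Det_n)\ge2^{n-1}+n-2>\rk(\per_n).
\]
\end{thm}

\begin{proof}
We may again assume that $\K$ is infinite. Take a decomposition of $\Det_n$ with $r$ terms, and put $Y=\Span\{v_{t,1}\otimes v_{t,2}\}$. Both $\dim M_2$ and $\dim Y$ equal the rank of the $r\times n^2$ matrix with rows $v_{t,1}\otimes v_{t,2}$. The space $Y$ contains the column space $\iota_2(\Lambda^2V)$ of $\Det_n\in V^{\otimes2}\otimes V^{\otimes(n-2)}$. So Lemma \ref{lem:excess} with $B=\K$ gives $\dim M_2\ge\binom n2+n-1$. By Lemma \ref{lem:chain},
\[
r\ge\binom n2+n-1+\sum_{j=3}^{n-1}\binom{n-1}{j}=2^{n-1}+n-2.\qedhere
\]
\end{proof}

Han, Ju and Kim also ask whether $\rk(\Det_n)$ outgrows every polynomial in $\rk(\per_n)$ \cite[Question 4.4]{HJK}. In characteristic zero, Theorem \ref{thm:Perm} turns this into the following question about the determinant alone, which Theorems \ref{thm:DetLower} and \ref{thm:DetUpper} leave open.

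\begin{question}
Let $\cha(\K)=0$. Does $\rk(\Det_n)^{1/n}$ tend to infinity?
\end{question}

\end{document}
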